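\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mg}{\mathcal{M}_{g,1}}
\newcommand{\Hg}{\mathcal{H}_{g,1}}
\newcommand{\hp}{\widehat{\pi}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
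\DeclareMathOperator{\vol}{vol}

\title[Homology cobordisms of surface bundles]
{Rigidity of hyperbolic surface bundles under homology cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed oriented $3$-manifold is homology cobordant to a hyperbolic one, and homology cobordism usually forgets geometry. We show that it remembers the geometry of a large class of surface bundles. Let $\varphi$ be a pseudo-Anosov mapping class acting unipotently on homology modulo a prime, for instance an element of the Torelli group. We first prove that if the mapping tori of $\varphi$ and $\psi$ are topologically homology cobordant over the circle, then $\varphi$ and $\psi$ are conjugate. For a closed fiber, we then prove that the mapping torus of $\varphi$ has the least simplicial volume in its homology cobordism class. We also show that an arbitrary pseudo-Anosov class acquires no new conjugates among mapping classes in the homology cobordism group of homology cylinders. The proofs use the action of homology cobordisms on the variety of $\SL_2$-representations of a surface group.
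\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Homology cylinders, introduced by Goussarov \cite{gou} and Habiro \cite{habiro}, are marked $3$-manifolds which homology cannot tell from a thickened surface. Over the surface $\Sigma_{g,1}$ of genus $g$ with one boundary component, their homology cobordism classes form the group $\Hg$ of Garoufalidis and Levine \cite{gl}, which contains the mapping class group $\Mg$. Sakasai \cite{sakasai} gives two reasons for studying it. One is to compare it with $\Mg$. The other is to use it for the homology cobordism classification of $3$-manifolds, in the way braids are used for links. Much of the work on $\Hg$ has concerned its abelian quotients; see Cha-Friedl-Kim \cite{cfk}, Sakasai \cite{sakasai} and Massuyeau-Sakasai \cite{ms}.

The first test of the classification program is the case of mapping tori. The injectivity of $\Mg\to\Hg$ says that distinct mapping classes give cylinders which are not homology cobordant relative to their markings. When the cylinders are closed up, the markings are lost. Stallings' theorem \cite{st} then gives only an isomorphism between completions of the fundamental groups, which has no reason to preserve the discrete groups.

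One does not expect much rigidity here, since Myers \cite{myers} showed that every closed oriented $3$-manifold is homology cobordant to a hyperbolic one. The closest rigidity theorems known to us concern ribbon concordance, where the fundamental group of the $4$-manifold is generated by that of its boundary. Under this hypothesis, Casson and Gordon \cite{cg} showed that the closed monodromy of a fibered slice knot extends over a handlebody, and Miyazaki \cite{miyazaki} deduced rigidity statements for fibered knots. See Agol \cite{agolribbon} and Baldwin-Hanselman-Sivek \cite{bhs} for recent work on ribbon concordance.

In this paper we prove rigidity for topological homology cobordisms, with no hypothesis on their fundamental groups. Let $\varphi$ be a pseudo-Anosov mapping class which acts unipotently on homology modulo a prime. The main theorem (Theorem \ref{thm:main}) states that {\it if the mapping torus of $\psi$ is homology cobordant over the circle to that of $\varphi$, then $\psi$ is conjugate to $\varphi$}. In particular, a pseudo-Anosov pure braid is determined up to conjugacy by the concordance class of its closure in the solid torus (Corollary \ref{cor:braid}). For a closed fiber we also prove that {\it the mapping torus of $\varphi$ minimizes the simplicial volume among all $3$-manifolds homology cobordant to it} (Theorem \ref{thm:volume}). Every closed hyperbolic $3$-manifold has a finite cover to which these theorems apply. For the group $\Hg$ no homological hypothesis is needed: a mapping class which is conjugate in $\Hg$ to a pseudo-Anosov class is conjugate to it in $\Mg$ (Theorem \ref{thm:H}).

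The method is a non-linear version of the Magnus representation. A homology cobordism gives an automorphism of the pro-$p$ completion of the fiber group (Section \ref{sec:bounding}), and hence a formal automorphism of the variety of $\SL_2$-representations at the trivial representation. Its derivative is a twisted Magnus matrix. From the symplecticity of this derivative we deduce that the formal automorphism is algebraic, although the infinite cyclic cover of the cobordism need not be of finite type. Its branch locus and its poles are then hypersurfaces invariant under the monodromy. A pseudo-Anosov class has no such hypersurface (Section \ref{sec:variety}), so we obtain an automorphism of the character variety. A theorem of March\'e and Simon \cite{marche} identifies it with a mapping class (Section \ref{sec:action}).

Varieties of representations were applied to link concordance and to the algebraic closure of a group by Levine \cite{levine}, and to ribbon concordance by Agol \cite{agolribbon}. The symplectic form is that of Goldman \cite{goldman}, and its vanishing on representations which extend over a null-homology is well known. The use of the absence of invariant hypersurfaces to rule out branching and poles has a precedent in the theory of H\'enon maps; compare Dujardin-Favre \cite{df}.

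All $4$-manifolds are topological and concordances are locally flat, so the results apply a fortiori in the smooth category. We refer to \cite{fm} for standard facts on mapping class groups.

\section{Homology cobordisms of surface bundles}\label{sec:statements}

Let $S$ be a compact connected oriented surface of negative Euler characteristic, possibly with boundary. We write $\Mod(S)$ for the group of isotopy classes of its orientation-preserving homeomorphisms, where neither homeomorphisms nor isotopies are required to fix the boundary. The mapping torus of $\varphi\in\Mod(S)$ is denoted by $T_\varphi$. We say that $\varphi$ is {\it unipotent modulo $p$} if it acts unipotently on $H_1(S;\F_p)$.

\begin{definition}\label{def:admissible}
Let $M$ be a compact connected oriented $3$-manifold. An {\it admissible cobordism} from $T_\varphi$ to $M$ consists of a compact connected oriented $4$-manifold $W$ with $\partial W=T_\varphi\cup_\partial(-M)$ and a map $f:W\to S^1$ extending the projection of $T_\varphi$, such that one of the following holds:
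\begin{itemize}
\item[(A)] for some prime $p$, the class $\varphi$ is unipotent modulo $p$ and $H_*(W,T_\varphi;\F_p)=0$;
\item[(B)] the inclusion $T_\varphi\to W$ induces an isomorphism on the rational homology of the infinite cyclic covers defined by $f$.
\end{itemize}
When $M=T_\psi$, the cobordism is {\it over the circle} if $f$ also extends the projection of $T_\psi$.
\end{definition}

\begin{example}
Suppose that $\varphi$ lies in the Torelli group, or more generally in the level $p$ subgroup of $\Mod(S)$. Then every integral homology cobordism starting at $T_\varphi$ is admissible, since the fibration class extends over it. It can be made a cobordism over the circle exactly when it identifies the two fibration classes in $H^1$. Every mapping class has a power of level $p$. By Agol's theorem \cite{agol}, every closed hyperbolic $3$-manifold therefore has a finite cover $T_\varphi$ with $\varphi$ pseudo-Anosov and unipotent modulo $p$.
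\end{example}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\varphi,\psi\in\Mod(S)$ with $\varphi$ pseudo-Anosov. If there is an admissible cobordism over the circle from $T_\varphi$ to $T_\psi$, then $\varphi$ and $\psi$ are conjugate in $\Mod(S)$. In particular, $T_\varphi$ and $T_\psi$ are orientation-preservingly homeomorphic.
\end{theorem}

\begin{corollary}\label{cor:braid}
Let $\beta$ and $\beta'$ be braids on $n$ strands, with $\beta$ pure and pseudo-Anosov. If their closures are concordant as oriented links in $S^1\times D^2\times[0,1]$, then $\beta$ and $\beta'$ are conjugate in the braid group.
\end{corollary}

In the next theorem nothing is assumed about the other end of the cobordism. We write $\|M\|$ for the simplicial volume.

\begin{theorem}\label{thm:volume}
Let $S$ be closed and let $\varphi\in\Mod(S)$ be pseudo-Anosov. If there is an admissible cobordism from $T_\varphi$ to $M$, then $\|M\|\ge\|T_\varphi\|$.
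\end{theorem}

\begin{corollary}\label{cor:finite}
Consider the closed hyperbolic surface bundles whose monodromy is unipotent modulo some prime. Two of them which are homology cobordant have the same volume, and each homology cobordism class contains only finitely many of them. None of them is homology cobordant to a graph manifold.
\end{corollary}

We finally turn to homology cylinders. Recall that such a cylinder is a compact oriented $3$-manifold $M$ whose boundary is the double of $\Sigma_{g,1}$, the two halves being parametrized by homology equivalences $i_+,i_-:\Sigma_{g,1}\to M$. Stacking makes their homology cobordism classes relative to the boundary into the group $\Hg$. By Stallings' theorem, $i_+^{-1}\circ i_-$ defines an action of $\Hg$ on every lower central quotient of $\pi_1(\Sigma_{g,1})$. The action extends that of $\Mg$ and fixes the boundary loop $\zeta$. Let $\Hg[\infty]$ be the subgroup acting trivially on all these quotients. An element of $\Mg$ is called pseudo-Anosov if its image in $\Mod(\Sigma_{g,1})$ is.

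\begin{theorem}\label{thm:H}
Let $g\ge1$ and $\varphi,\psi\in\Mg$ with $\varphi$ pseudo-Anosov. Suppose that $\varphi\cdot M=M\cdot\psi$ for some $M\in\Hg$. Then there is $h\in\Mg$ such that $\varphi h=h\psi$ and $h^{-1}\cdot M\in\Hg[\infty]$.
\end{theorem}

Taking $\psi=\varphi$, we see that the centralizer of a pseudo-Anosov class in $\Hg$ is, modulo $\Hg[\infty]$, its centralizer in $\Mg$. Since $\Mg\cap\Hg[\infty]$ is trivial, such a class has a $k$-th root in $\Hg$ only if it has one in $\Mg$.

\section{Bounding automorphisms}\label{sec:bounding}

Fix a prime $p$ and denote pro-$p$ completions by a hat. Put $\pi=\pi_1(S)$. This group embeds in $\hp$.

\begin{definition}
An automorphism $\theta$ of $\hp$ is {\it bounding} if there are a connected manifold or CW-complex $V$, maps $i,j:S\to V$ and a homomorphism $\kappa:\pi_1(V)\to\hp$ such that:
\begin{itemize}
\item[(i)] up to inner automorphisms, $\kappa\circ i$ is the inclusion $\pi\subset\hp$ and $\kappa\circ j=\theta|_\pi$;
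\item[(ii)] $j|_{\partial S}=i\circ\varepsilon$ for an orientation-preserving homeomorphism $\varepsilon$ of $\partial S$;
\item[(iii)] the $2$-cycle $i(S)-j(S)$ is zero in $H_2(V;\Q)$.
\end{itemize}
\end{definition}

No finiteness is required of $V$. A bounding automorphism permutes the conjugacy classes of the boundary loops. Its inverse is bounding, as one sees by exchanging $i$ and $j$ and replacing $\kappa$ by $\theta^{-1}\kappa$.

\begin{example}\label{ex:cylinder}
The automorphism $i_+^{-1}\circ i_-$ of $\hp$ induced by a homology cylinder $M$ is bounding, with $V=M$. It is the completion of the automorphism of the acyclic closure studied in \cite{sakasai}.
\end{example}

\begin{proposition}\label{prop:cobordism}
Let $W$ be an admissible cobordism from $T_\varphi$ to $M$, and let $W_\infty$ be its infinite cyclic cover. For a suitable prime $p$, we have:
\begin{itemize}
\item[(1)] The inclusion $\pi\subset\hp$ factors through a homomorphism $\kappa:\pi_1(W_\infty)\to\hp$.
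\item[(2)] If $M=T_\psi$ with $\psi\in\Mod(S)$ and $W$ is over the circle, then there is a bounding automorphism $\theta$ with $\varphi\theta=\theta\psi$ in $\Out(\hp)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $W_n$ be the $n$-fold cyclic cover. We first find $p$ and $n$ such that $\varphi^n$ is unipotent modulo $p$ and $H_*(W_n,T_{\varphi^n};\F_p)=0$. In case (A), take $n=1$. In case (B), the finitely generated $\Z[t^{\pm1}]$-module $H_*(W_\infty,S\times\mathbb{R};\Z)$ is $\Z$-torsion, so it is annihilated by a non-zero integer. If $p$ is prime to this integer, the relative homology with $\F_p$-coefficients vanishes for $W_\infty$, and hence for every $W_n$ by the Wang sequence. We choose $n$ so that $\varphi^n$ has level $p$.

(1) Put $G=\pi_1(W_n)$ and $N=\pi_1(W_\infty)$. The automorphisms of $\hp$ acting trivially on $H_1(S;\F_p)$ form a pro-$p$ group. Hence the action of $\Z$ on $\hp$ through $\varphi^n$ extends to $\Z_p$, and the pro-$p$ completion of $\pi_1(T_{\varphi^n})$ is $\hp\rtimes\Z_p$. By the mod $p$ form of Stallings' theorem \cite{st}, the inclusion identifies this group with $\widehat G$. The projection $\widehat G\to\Z_p$ is induced by the lift of $f$ to $W_n$. Therefore $N$ is mapped into $\hp$, which gives $\kappa$.

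(2) Let $i,j:S\to W_\infty$ be the inclusions of the two fibers lying over a point of $\mathbb{R}$. The proper map $W_\infty\to\mathbb{R}$ defines a class in $H^1_c(W_\infty)$. Its Poincar\'e dual in $H_3(W_\infty,\partial W_\infty)$ has boundary $\pm(i(S)-j(S))$, so this cycle is null-homologous.

By duality, $H_*(W_n,T_{\psi^n};\F_p)=0$, so $\pi_1(T_{\psi^n})$ has dense image in $\widehat G$. The closure $P$ of $\kappa j(\pi)$ is thus normal in $\widehat G$ with procyclic quotient. As this quotient maps onto $\widehat G/\hp=\Z_p$, we have $P=\hp$. So $\kappa j$ extends to a surjective endomorphism $\theta$ of $\hp$. It is an automorphism because finitely generated profinite groups are Hopfian, and it is bounding.

The conjugation action of $\pi_1(W)$ on $G$ extends to $\widehat G$ and preserves $\hp$. The stable letter of $\pi_1(T_\varphi)$ acts on $\hp$ by $\varphi$, and that of $\pi_1(T_\psi)$ acts by $\theta\psi\theta^{-1}$. These two letters differ by an element of $N$, which acts by an inner automorphism.
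\end{proof}

Theorems \ref{thm:main} and \ref{thm:H} will follow from the next statement, whose proof takes up Sections \ref{sec:variety} and \ref{sec:action}.

\begin{theorem}\label{thm:core}
Let $\varphi,\psi\in\Mod(S)$ with $\varphi$ pseudo-Anosov, and let $\theta$ be a bounding automorphism with $\varphi\theta=\theta\psi$ in $\Out(\hp)$. Then there is $h\in\Mod(S)$ such that $\theta=h$ in $\Out(\hp)$ and $\varphi h=h\psi$ in $\Mod(S)$.
\end{theorem}

\section{The representation variety of a closed surface}\label{sec:variety}

In this section $\Sigma$ is a closed oriented surface of genus $g\ge2$ and $\pi=\pi_1(\Sigma)$. Let $\R=\Hom(\pi,\SL_2)$ be the fiber over $1$ of the product of commutators $\SL_2^{2g}\to\SL_2$. It is a scheme defined over $\Z$, which we consider over $\C$ unless otherwise stated. Let $\R^\circ$ be the open set of representations which centralize no non-zero element of $\mathfrak{sl}_2$. It is the set of points of $\R$ where the product of commutators is a submersion \cite{goldman}. Put $d=6g-3$.

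The geometry of $\R$ has been studied by Li \cite{li} and by Rapinchuk, Benyash-Krivetz and Chernousov \cite{rbc}. We claim no novelty for the next three lemmas, but we prove them in the form we need.

We use the Hodge-Deligne polynomial $E(\R)$, defined with compactly supported cohomology. For odd $q$, the non-trivial irreducible characters of $\Gamma=\SL_2(\F_q)$ have degrees $q$, $q+1$, $q-1$, $\frac{q+1}2$, $\frac{q-1}2$, with multiplicities $1$, $\frac{q-3}2$, $\frac{q-1}2$, $2$, $2$. By Frobenius' formula,
\begin{equation}\label{eq:count}
|\R(\F_q)|=|\Gamma|\sum_\chi\Bigl(\frac{|\Gamma|}{\chi(1)}\Bigr)^{2g-2}
=(q^3-q)^{2g-1}+O(q^{4g})
\end{equation}
is a polynomial in $q$. By Katz's theorem \cite{katz}, $E(\R)(u,v)$ is this polynomial evaluated at $q=uv$.

\begin{lemma}\label{lem:normal}
$\R$ is a normal irreducible variety of dimension $d$, and $\R-\R^\circ$ has codimension at least two.
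\end{lemma}

\begin{proof}
Locally $\R$ is cut out by three equations, so all its components have dimension at least $d$. The leading term $q^d$ of \eqref{eq:count} shows that there is exactly one component and that it has dimension $d$. Thus $\R$ is a local complete intersection. The centralizer of a line in $\mathfrak{sl}_2$ is one-dimensional, so $\dim(\R-\R^\circ)\le2g+2\le d-2$. Serre's criterion gives the normality.
\end{proof}

\begin{lemma}\label{lem:pi1}
For $g\ge3$, the variety $\R^\circ$ is simply connected.
\end{lemma}

\begin{proof}
We use the following case of \cite[Lemma 1.5]{nori}. If $X\to Y$ is a smooth surjection of smooth connected varieties with connected general fiber $F$, then $\pi_1(F)\to\pi_1(X)\to\pi_1(Y)\to1$ is exact.

Let $C=\mathrm{diag}(\mu,\mu^{-1})$ with $\mu\ne\pm1$. We first show that
\[F=\{(A,B)\in\SL_2^2\mid ABA^{-1}=CB\}\]
is simply connected. The matrices $B$ with $\tr B=\tr CB$ form the simply connected affine quadric
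\[Q=\left\{\begin{pmatrix}a&b\\c&\mu a\end{pmatrix}\ \middle|\ \mu a^2-bc=1\right\}.\]
For $B\in Q$, neither $B$ nor $CB$ is scalar, so they are conjugate. The solutions of the linear equation $AB=CBA$ form a vector bundle of rank two over $Q$, and $F$ is its subset $\det A=1$. Hence $F\to Q$ is a smooth surjection. Let $B^0$ be the traceless part of $B$ and put $s=(\tr B)^2/4-1$. If $A_B$ is one point of the fiber over $B$, then the whole fiber is
\[\{A_B(x+yB^0)\mid x^2-sy^2=1\}.\]
For $s\ne0$ it is isomorphic to $\C^\times$. So $F$ is connected, and $\pi_1(F)$ is generated by a loop in a general fiber.

Take a small holomorphic disk in $Q$ on which $s$ is a coordinate centered at $0$, by letting $b=1$ and $a$ be close to $2/(1+\mu)$. Its preimage in $F$ is the part $|s|<\epsilon$ of the surface $Z=\{x^2-sy^2=1\}\subset\C^3$. The substitutions $x=\pm(1+zy^2)$, $s=z(2+zy^2)$ cover $Z$ by two copies of $\C^2$ with connected intersection, so $Z$ is simply connected. For $r\ge1$, the maps $(x,y,s)\mapsto(x,ry,s/r^2)$ preserve the part $|s|<\epsilon$, and they eventually carry any compact set into it. This part is therefore simply connected, and so is $F$.

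Now write the surface relation as $[A,B]=C(u)$, where $u\in\SL_2^{2g-2}$ records the first $g-1$ handles. Consider the projection to $u$ of the dense open subset $\{[A,B]\ne1\}$ of $\R^\circ$. It is a smooth surjection onto $\{u\mid C(u)\ne1\}$, because the commutator map of $\SL_2$ is onto and is a submersion at every non-commuting pair. Its general fiber is isomorphic to some $F$ as above. Its base is the complement of a subvariety of codimension three in $\SL_2^{2g-2}$, by Lemma \ref{lem:normal} in genus $g-1$, and so is simply connected. The claim follows.
\end{proof}

\begin{lemma}\label{lem:ufd}
For $g\ge3$, the ring $\C[\R]$ is a unique factorization domain whose units are constant.
\end{lemma}

\begin{proof}
Since $\R^\circ$ is smooth and simply connected, its units are constant and $H^2(\R^\circ;\Z)$ is torsion free. Moreover $c_1:\mathrm{Pic}(\R^\circ)\to H^2(\R^\circ;\Z)$ is injective. Indeed, $c_1$ is injective on a smooth projective compactification, which is simply connected, and the kernel of restriction on $H^2$ is generated by the boundary divisors.

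Chern classes have type $(1,1)$ in the mixed Hodge structure \cite{deligne}, so it suffices to show that $h^{1,1}(H^2(\R^\circ))=0$. The group $H^k(\R^\circ)$ has weights at least $k$, and $H^1(\R^\circ)=0$. By Poincar\'e duality, $h^{1,1}(H^2(\R^\circ))$ is therefore the coefficient of $(uv)^{d-1}$ in $E(\R^\circ)$. By Lemma \ref{lem:normal} we may replace $\R^\circ$ by $\R$ here. The coefficient vanishes by \eqref{eq:count}, as $4g\le d-2$. Hence the divisor class group of $\R$ is trivial.
\end{proof}

Let $\A=\C[\R]^{\SL_2}$ be the ring of the character variety. It is generated by the trace functions $t_\gamma$ for $\gamma\in\pi$, and $\Out(\pi)$ acts on it. A {\it multicurve} is an isotopy class of a possibly empty union of disjoint essential simple closed curves. We need two known results.

\begin{theorem}\label{thm:known}
$(1)$ {\rm (Bullock \cite{bullock}, Przytycki-Sikora \cite{ps}, Charles-March\'e \cite{cm})} The products $t_{c_1}\cdots t_{c_k}$, where $c_1\sqcup\cdots\sqcup c_k$ ranges over the multicurves, form a basis of $\A$.

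\noindent
$(2)$ {\rm (March\'e-Simon \cite{marche})} For $g\ge3$, the group of $\C$-algebra automorphisms of $\A$ is $H^1(\Sigma;\Z/2)\rtimes\Out(\pi)$, where $e\in H^1(\Sigma;\Z/2)$ acts by $t_\gamma\mapsto(-1)^{e(\gamma)}t_\gamma$.
\end{theorem}

\begin{lemma}\label{lem:hypersurface}
Let $g\ge3$ and let $\varphi\in\Aut(\pi)$ represent a mapping class with no periodic essential simple closed curve. Then every eigenvector of $\varphi$ in $\A$ is constant, and no non-empty hypersurface of $\R$ is invariant under both $\varphi$ and $\SL_2$.
\end{lemma}

\begin{proof}
The finitely many multicurves which occur in the expansion of an eigenvector are permuted by $\varphi$, so only the empty one can occur. By Lemma \ref{lem:ufd}, a hypersurface has a reduced equation which is unique up to a scalar. If the hypersurface is invariant, the equation is an eigenvector of $\varphi$. It lies in $\A$ because $\SL_2$ has no non-trivial character.
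\end{proof}

\section{The action of a bounding automorphism}\label{sec:action}

We keep the notation of the previous section and fix an embedding $\Q_p\subset\C$. Let $\OO$ be the completion of the local ring of $\R$ at the trivial representation. Normal varieties are analytically irreducible, so $\OO$ is a domain containing $\C[\R]$. We denote its field of fractions by $\mathbb{K}$.

Let $\mathfrak{m}\subset\Q_p[\R]$ be the ideal of the trivial representation and put $\OO_k=\Q_p[\R]/\mathfrak{m}^k$. The universal representation $\pi\to\SL_2(\OO_k)$ takes values in the kernel of reduction modulo $\mathfrak{m}$, which is a unipotent group over $\Q_p$. A finitely generated subgroup of such a group has pro-$p$ closure. Hence the representation has a unique continuous extension to $\hp$. Since $\OO=\varprojlim\,(\OO_k\otimes_{\Q_p}\C)$, we obtain
\[\rho:\hp\longrightarrow\SL_2(\OO).\]
For $\theta\in\Aut(\hp)$, the representations $(\rho\circ\theta)|_\pi$ modulo $\mathfrak{m}^k$ are classified by compatible endomorphisms of the rings $\OO_k$. In this way $\Aut(\hp)$ acts on $\OO$ by $\C$-algebra automorphisms, with
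\[\theta(\rho(\gamma))=\rho(\theta(\gamma))\qquad(\gamma\in\hp).\]
This action extends that of $\Aut(\pi)$ on $\C[\R]$. It commutes with conjugation by $\SL_2(\Q_p)$, and hence by $\SL_2(\C)$ by Zariski density. We write $t_\gamma=\tr\rho(\gamma)$ for all $\gamma\in\hp$. Inner automorphisms fix these elements.

\begin{proposition}\label{prop:algebraic}
If $\theta$ is bounding, then every element of $\theta(\A)$ is algebraic over the function field $\C(\R)$.
\end{proposition}

\begin{proof}
Take $V,i,j,\kappa$ as in the definition, and put $\sigma=\rho\circ\kappa:\pi_1(V)\to\SL_2(\mathbb{K})$. Consider the $\mathbb{K}$-vector spaces
\[H=H^1(\Sigma;\Ad\sigma i),\qquad H'=H^1(\Sigma;\Ad\sigma j).\]
Up to conjugation, $\sigma i$ is the generic point of $\R$, and $\sigma j$ is obtained from it by applying the field automorphism $\theta$. Neither has a non-zero invariant in $\mathfrak{sl}_2(\mathbb{K})$. Hence $H$ and $H'$ have dimension $6g-6$. The cup product and the trace form give them symplectic forms $\omega$ and $\omega'$.

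Let $L$ be the image of $(i^*,j^*):H^1(V;\Ad\sigma)\to H\oplus H'$. For $u,v\in H^1(V;\Ad\sigma)$ we have
\[\omega(i^*u,i^*v)-\omega'(j^*u,j^*v)=\langle\tr(u\cup v),\,i_*[\Sigma]-j_*[\Sigma]\rangle=0.\]
So $L$ is isotropic for $\omega\oplus(-\omega')$, and $\dim L\le6g-6$.

Every $\C$-derivation $D$ of the field $\mathbb{K}$, continuous or not, defines a cocycle
\[u_D(\gamma)=D(\sigma(\gamma))\,\sigma(\gamma)^{-1}\in\mathfrak{sl}_2(\mathbb{K})\qquad(\gamma\in\pi_1(V)).\]
The Zariski tangent space of $\R$ at a representation is its space of cocycles. So the cocycles for $\Ad\sigma i$ correspond exactly to the derivations $\C(\R)\to\mathbb{K}$. In characteristic zero all of these extend to $\mathbb{K}$. Hence the projection $L\to H$ is onto, and it is an isomorphism by the bound on $\dim L$.

Suppose now that $D$ vanishes on $\C(\R)$. Then $i^*[u_D]=0$, and therefore $j^*[u_D]=0$. As $j^*u_D$ is a coboundary,
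\[D(t_{\theta(\gamma)})=\tr\bigl(u_D(j\gamma)\,\sigma(j\gamma)\bigr)=0\qquad(\gamma\in\pi).\]
An element annihilated by all derivations over $\C(\R)$ is algebraic over $\C(\R)$.
\end{proof}

For a homology cylinder, the subspace $L$ in this proof is the graph of the Magnus representation with coefficients in $\Ad\sigma$.

\begin{proposition}\label{prop:closed}
Let $g\ge3$ and let $\varphi,\psi,\theta$ be as in Theorem $\ref{thm:core}$ with $S=\Sigma$. Then there is $h\in\Mod(\Sigma)$ such that $\theta$ and $h$ agree on $\A$.
\end{proposition}

\begin{proof}
Represent $\varphi$ and $\psi$ by automorphisms of $\pi$. Since inner automorphisms fix traces, we have $\varphi(\theta\A)=\theta(\psi\A)=\theta\A$. So the finitely generated subring $\mathcal{B}\subset\OO$ generated by $\C[\R]$ and $\theta\A$ is preserved by $\varphi$ and by $\SL_2$. Its field of fractions $\mathbb{L}$ is a finite extension of $\C(\R)$ by Proposition \ref{prop:algebraic}.

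The prime divisors of $\R$ which ramify in $\mathbb{L}$ form a finite set, and it is invariant under $\varphi$ and $\SL_2$. This set is empty by Lemma \ref{lem:hypersurface}. By the Zariski-Nagata purity theorem, the normalization of $\R^\circ$ in $\mathbb{L}$ is a connected finite \'etale cover of $\R^\circ$. Lemma \ref{lem:pi1} now gives $\mathbb{L}=\C(\R)$.

Next, the prime divisors along which some element of $\mathcal{B}$ has a pole also form a finite invariant set, which is again empty. As $\R$ is normal, $\mathcal{B}=\C[\R]$. We conclude that $\theta\A\subset\A$.

If $\psi^k$ fixed an essential simple closed curve $c$ for some $k\ge1$, then $\theta(t_c)$ would be a non-constant element of $\A$ fixed by $\varphi^k$. This is impossible by Lemma \ref{lem:hypersurface}. Hence that lemma applies to $\psi$ as well, and the above argument for the relation $\psi\theta^{-1}=\theta^{-1}\varphi$ gives $\theta^{-1}\A\subset\A$.

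Thus $\theta$ restricts to an automorphism of $\A$. It preserves the value at the trivial representation, so by Theorem \ref{thm:known} (2) it is induced by an element $h\in\Out(\pi)$.

It remains to see that $h$ preserves the orientation. For $a\in H^1(\Sigma;\Q_p)$, evaluate the equality $t_{\theta(\gamma)}=t_{h(\gamma)}$ on the representation $\gamma\mapsto\mathrm{diag}(e^{sa(\gamma)},e^{-sa(\gamma)})$ over $\Q_p[[s]]$. We get $a(\theta\gamma)^2=a(h\gamma)^2$ for all $a$ and $\gamma$, so $\theta^*=\pm h^*$ on $H^1(\Sigma;\Q_p)$. The class $\kappa^*a\in H^1(V;\Q_p)$ restricts to $a$ under $i$ and to $\theta^*a$ under $j$. Since $i_*[\Sigma]=j_*[\Sigma]$, the map $\theta^*$ preserves the intersection form, and hence so does $h^*$.
\end{proof}

We reduce the general case to this one by taking branched covers.

\begin{proof}[Proof of Theorem $\ref{thm:core}$]
Now $\pi=\pi_1(S)$. The open characteristic subgroups $U$ of $\hp$ form a basis of neighborhoods of $1$. Let $\Sigma_U$ be the closed surface obtained by capping off the cover of $S$ with deck group $G_U=\hp/U$, and put $\pi_U=\pi_1(\Sigma_U)$. Let $m_1,\ldots,m_b$ be the orders in $G_U$ of the boundary loops. By the Riemann-Hurwitz formula, for all small $U$ the genus of $\Sigma_U$ is at least three and all $m_l$ are at least two. We consider only such $U$.

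(Step 1) {\it We obtain a mapping class of $\Sigma_U$.} The group $\hp_U$ is the quotient of $U$ by the closed normal subgroup generated by the lifted boundary loops. So $\theta$ induces an automorphism $\theta_U$ of $\hp_U$. To see that it is bounding, take the cover of $V$ corresponding to $\kappa^{-1}(U)$. The preimage of the cycle $i(S)-j(S)$ is null-homologous in this cover by the transfer. Attach a disk to the cover along the image of each lifted boundary circle. Both lifted maps then extend over $\Sigma_U$, with the same homology class, and $\kappa$ induces the required homomorphism to $\hp_U$.

Since $\hp=\pi U$, we can represent $\varphi$ and $\psi$ by automorphisms of $\pi$ so that $\varphi\theta=\Inn(w)\,\theta\psi$ with $w\in U$. These representatives determine lifts $\varphi_U,\psi_U\in\Mod(\Sigma_U)$ with $\varphi_U\theta_U=\theta_U\psi_U$ in $\Out(\hp_U)$. The lifted invariant foliations have at least $m_l\ge2$ prongs at each filled puncture, so $\varphi_U$ is pseudo-Anosov. Proposition \ref{prop:closed} gives $h_U\in\Mod(\Sigma_U)$ which agrees with $\theta_U$ on trace functions.

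(Step 2) {\it It descends to $S$.} The group $\Mod(\Sigma_U)$ acts faithfully on trace functions. So the relations satisfied by $\theta_U$ give
\[\varphi_Uh_U=h_U\psi_U,\qquad h_U\,x\,h_U^{-1}=\theta(x)\quad(x\in G_U).\]
Let $\Delta_U$ be the fundamental group of the orbifold $\Sigma_U/G_U$. Since $\pi_U$ has no center and $G_U$ embeds in $\Out(\pi_U)$, the group $\Delta_U$ is the preimage of $G_U$ in $\Aut(\pi_U)$. Hence a representative of $h_U$ extends uniquely to an automorphism of $\Delta_U$, which induces $\theta$ on $G_U$ up to an inner automorphism.

By the Dehn-Nielsen theorem for orbifolds \cite{mh}, the orientation-preserving subgroup of $\Out(\Delta_U)$ is the subgroup of $\Mod(S)$ which preserves the orders $m_l$. So $h_U$ is a lift of a unique class $h^U\in\Mod(S)$. It satisfies $\varphi h^U=h^U\psi$, and $h^U=\theta$ in $\Out(G_U)$.

(Step 3) {\it The class $h^U$ does not depend on $U$.} Let $U'\subset U$, and represent $h^{U'}$ by an automorphism of $\pi$ which induces $h_{U'}$. It also induces a class $k\in\Mod(\Sigma_U)$. The branched cover $\Sigma_{U'}\to\Sigma_U$ gives a homomorphism $\pi_{U'}\to\pi_U$ whose image has finite index. Pulling representations back along it, we see that $k$ and $\theta_U$, and hence $k$ and $h_U$, agree on $t_\gamma$ for $\gamma$ in this image.

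Every essential simple closed curve $c$ on $\Sigma_U$ has a power $c^r$ in the image, and $t_{c^r}$ is a polynomial of degree $r$ in $t_c$. Theorem \ref{thm:known} (1) shows that $k(c)=h_U(c)$ for all $c$. As the genus is at least three, $k=h_U$. Therefore $h^{U'}=h^U$.

Let $h$ be this common class. Then $h^{-1}\theta$ induces an inner automorphism of every $G_U$, and so it is inner by the compactness of $\hp$.
\end{proof}

\section{Conjugacy of mapping classes}\label{sec:conjugacy}

\begin{proof}[Proof of Theorem $\ref{thm:main}$]
Combine Proposition \ref{prop:cobordism} (2) with Theorem \ref{thm:core}.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:braid}$]
Let $S$ be the disk with $n$ holes. The closure of $\beta'$ has $n$ components, so both braids are pure and act trivially on $H_1(S)$. The exterior of the concordance is an integral homology cobordism from $T_\beta$ to $T_{\beta'}$. Both fibration classes come from the projection to $S^1$, so it is an admissible cobordism over the circle.

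Let $\theta$ and $h$ be given by Proposition \ref{prop:cobordism} and Theorem \ref{thm:core}. The automorphism $\theta$ fixes the homology class of the outer boundary, so $h$ preserves this boundary component. Thus $h$ is represented by a braid, and $\beta'=h^{-1}\beta h\,\tau^k$ for some $k\in\Z$, where $\tau$ is the full twist. Comparing the sums of the pairwise linking numbers, we get $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:H}$]
Put $\pi=\pi_1(\Sigma_{g,1})$ and let $\theta\in\Aut(\hp)$ be induced by $M$. It is bounding by Example \ref{ex:cylinder}, and $\varphi\theta=\theta\psi$ in $\Aut(\hp)$. By Theorem \ref{thm:core}, we can write $\theta=\Inn(w)\,h_0$ with $h_0\in\Mg$ and $w\in\hp$.

Both $\theta$ and $h_0$ fix $\zeta$, so $w$ commutes with $\zeta$. Let $\Gamma_k\pi$ denote the lower central series. Centralizers of non-trivial elements in a free pro-$p$ group are procyclic. Moreover $\zeta$ is not a $p$-th power in $\hp$, as its class in $\Gamma_2\pi/\Gamma_3\pi$ is primitive. Hence $w=\zeta^a$ with $a\in\Z_p$.

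Each $\pi/\Gamma_k\pi$ embeds in its pro-$p$ completion, where it is preserved by $\theta h_0^{-1}=\Inn(\zeta^a)$. For $k=4$, this automorphism sends a standard generator $x$ to $[\zeta,x]^ax$. The class of $[\zeta,x]$ in $\Gamma_3\pi/\Gamma_4\pi$ is primitive, since its expansion in the tensor algebra has a coefficient $\pm1$. It follows that $a\in\Z$.

Conjugation by $\zeta$ is induced by a Dehn twist along the boundary. So $\theta$ is induced by an element $h\in\Mg$, and $h^{-1}\cdot M$ acts trivially on every $\pi/\Gamma_k\pi$. Finally, $\varphi h=h\psi$ because $\Mg$ acts faithfully on $\pi$.
\end{proof}

\section{Simplicial volume}\label{sec:volume}

The holonomy representation of $T_\varphi$ need not extend over an admissible cobordism. We show that its restriction to the fiber can be approximated by representations which extend over the infinite cyclic cover, and that this suffices. Let $S$ be closed and let $W$ be as in Theorem \ref{thm:volume}. Put $N=\pi_1(W_\infty)$. By Proposition \ref{prop:cobordism} (1), the group $\pi$ is a subgroup of $N$.

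\begin{lemma}\label{lem:dense}
The representations $\pi\to\SL_2(\C)$ which extend to $N$ are dense in $\R(\C)$ for the Euclidean topology.
\end{lemma}

\begin{proof}
The entries of $\rho\circ\kappa:N\to\SL_2(\mathbb{K})$ generate a countable field $\mathbb{K}_0$ containing $\Q(\R)$. A point of $\R(\C)$ lying on no proper subvariety defined over $\Q$ determines an embedding $\Q(\R)\to\C$. This embedding extends to $\mathbb{K}_0$, so the point extends to a representation of $N$. Since $\R$ is irreducible, such points are dense by Baire's theorem.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:volume}$]
By Thurston's theorem, $T=T_\varphi$ is hyperbolic. Let $v_3$ be the volume of a regular ideal tetrahedron, so that $\vol(T)=v_3\|T\|$ \cite[Chapter 6]{thurston}. Choose real singular fundamental cycles $z$ of $T$ and $z'$ of $M$, and a chain $w$ in $W$ with $\partial w=z-z'$. Lifting each simplex to $W_\infty$, we obtain chains $\bar z,\bar z',\bar w$. The chain $\bar z-\bar z'-\partial\bar w$ projects to zero in $W$. It is therefore of the form $(t-1)y$, where $t$ generates the deck group and $y$ is a finite chain. With $P_m=1+t+\cdots+t^{m-1}$, we have
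\begin{equation}\label{eq:chain}
P_m\bar z=P_m\bar z'+\partial(P_m\bar w)+(t^m-1)y\qquad(m\ge1).
\end{equation}

Let $\sigma:N\to\SL_2(\C)$ be a representation, and let $e:\widetilde W\to\mathbb{H}^3$ be a $\sigma$-equivariant map on the universal cover, not necessarily continuous. To a singular $3$-simplex of $W_\infty$, assign the signed volume of the geodesic tetrahedron spanned by the images under $e$ of the vertices of a lift. This defines a cocycle $\vol_e$ bounded by $v_3$. By \eqref{eq:chain},
\begin{equation}\label{eq:bound}
\vol_e(P_m\bar z)\le v_3\,(m\,|z'|_1+2\,|y|_1),
\end{equation}
where $|\cdot|_1$ is the $\ell^1$-norm.

Let $e_0:\widetilde T\to\mathbb{H}^3$ be the developing map. Lift the holonomy to $\SL_2(\C)$ and let $\sigma_0$ be its restriction to $\pi$. Then $\vol_{e_0}(P_m\bar z)=m\vol(T)$.

Fix $m$. The chain $P_m\bar z$ has finitely many vertices, and we choose one lift of each to $\widetilde T\subset\widetilde W$. These lifts lie in distinct free $N$-orbits. For every $\sigma$ we can therefore choose $e$ to agree with $e_0$ on them. The number $\vol_e(P_m\bar z)$ then depends only on $\sigma|_\pi$, and it tends to $m\vol(T)$ as $\sigma|_\pi$ tends to $\sigma_0$. Lemma \ref{lem:dense} and \eqref{eq:bound} give
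\[m\vol(T)\le v_3\,(m\,|z'|_1+2\,|y|_1).\]
Dividing by $m$ and letting $m\to\infty$, we obtain $\|T\|\le|z'|_1$. As $z'$ was arbitrary, $\|T\|\le\|M\|$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:finite}$]
Apply Theorem \ref{thm:volume} from each end of the cobordism to get the equality of volumes. There are only finitely many closed hyperbolic $3$-manifolds of a given volume, and graph manifolds have zero simplicial volume \cite[Chapter 6]{thurston}.
\end{proof}

\begin{remark}
Our arguments do not treat reducible monodromies, which have invariant hypersurfaces, or the case of equality in Theorem \ref{thm:volume}. They also do not cover arbitrary concordances of fibered knots. The monodromy of a non-trivial fibered knot is never unipotent modulo a prime, so only the concordances satisfying (B) are admissible.
\end{remark}

\end{document}
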